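\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\rmax}{\widetilde{\max}}
\newcommand{\ddc}{dd^c}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]
\numberwithin{equation}{section}

\title[The $J$-equation on K\"ahler varieties]{A Nakai-Moishezon criterion with optimal estimates for the $J$-equation on K\"ahler varieties}
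\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $J$-equation on a compact K\"ahler manifold is known to have a smooth solution exactly when the pair of K\"ahler classes is $J$-positive. We prove that on any compact normal K\"ahler variety it has a solution with vanishing Lelong numbers exactly when the pair is $J$-nef. The solution is unique and smooth away from the singular set and the null locus $N$, and its potential has at worst $\log\log$ singularities along $N$. This estimate is new even on manifolds, and it is attained in every dimension. For $J$-positive pairs the potential is bounded, which proves a conjecture of Song. We also determine exactly when Song's Nakai-Moishezon criterion extends to semi-positive classes.
\end{abstract}

\maketitle

\section{Introduction}

Donaldson \cite{Do} and X.X. Chen \cite{Ch} were led to the $J$-equation by the study of moment maps and of the Mabuchi energy. Let $X$ be a compact connected normal K\"ahler variety of dimension $n\geq 2$ with K\"ahler forms $\omega\in\alpha$ and $\chi\in\beta$. The equation is
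\begin{equation}\label{jeq}
c\,T^n=n\,T^{n-1}\wedge\chi,\qquad c=n\,\frac{\alpha^{n-1}\cdot\beta}{\alpha^n}.
\end{equation}
By a \emph{solution} we mean a K\"ahler current $T=\omega+\ddc\varphi$ which satisfies (\ref{jeq}) on $X_\reg$ in the sense of non-pluripolar products \cite{BEGZ}. For bounded $\varphi$ these are the Bedford-Taylor products.

For an irreducible subvariety $Z$ of dimension $m$ we put
$$J(Z)=(c\,\alpha^m-m\,\alpha^{m-1}\cdot\beta)\cdot Z .$$
The pair $(\alpha,\beta)$ is \emph{$J$-positive} if $J(Z)>0$ for all $Z\neq X$, and \emph{$J$-nef} if $J(Z)\geq0$ for all $Z$. We call $Z$ \emph{null} if $J(Z)=0$. The \emph{null locus} $N$ is the union of the null subvarieties $Z\ne X$.

For smooth $X$, Song-Weinkove \cite{SW} showed that a smooth solution exists exactly when $\alpha$ contains a subsolution, that is, a K\"ahler form $A$ with
\begin{equation}\label{cone}
cA^{n-1}-(n-1)A^{n-2}\wedge\chi>0 .
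\end{equation}
Lejmi-Sz\'ekelyhidi \cite{LS} conjectured that this is equivalent to $J$-positivity. After the work of Collins-Sz\'ekelyhidi \cite{CS}, G. Chen \cite{ChG} and Datar-Pingali \cite{DaP}, the conjecture was proved by Song \cite{So}. For other Hessian equations see \cite{CNX, FLZZ1}. The main theorem of \cite{So} produces a subsolution near any $J$-positive variety embedded in a K\"ahler manifold. It does not solve the equation on the variety, and Song proposed the following.

\begin{conjecture}[{\cite[Conjecture 1.2]{So}}]\label{conj}
For a $J$-positive pair on a normal K\"ahler variety, (\ref{jeq}) has a unique solution with bounded potential.
\end{conjecture}

Song further expected a solution with vanishing Lelong numbers for every $J$-nef pair.

On manifolds, much is now known about $J$-nef pairs. Murakami \cite{Mu} constructed a unique admissible weak solution. Fang-Ma \cite{FM} proved that $N$ is analytic and that the solution is smooth outside $N$; see also \cite{L1}. Liu \cite{L2} solved the equation at the minimal slope even for unstable pairs. Less is known about the size of the potential. It is bounded if $\alpha$ contains a K\"ahler form satisfying (\ref{cone}) with $\geq$ in place of $>$ \cite{FLSW, FZ}, and Fang-Ma ask when it is bounded in general. Fu-Li-Zhang-Zhang \cite{FLZZ2} showed that it stays within a bounded distance of an envelope of subsolutions, which leaves open how singular that envelope can be.

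Our main result covers all $J$-nef pairs on all normal varieties, and it gives the optimal bound for the potential. We use the convention $\dist(\cdot,\emptyset)=1$.

\begin{theorem}\label{main1}
Let $X,\omega,\chi$ be as above. The following conditions are equivalent.
\begin{enumerate}
\item The pair $(\alpha,\beta)$ is $J$-nef.
\item Equation (\ref{jeq}) has a solution $T=\omega+\ddc\varphi$ whose pull-back to a resolution of $X$ has vanishing Lelong numbers.
\end{enumerate}
If they hold, then $N$ is a proper analytic subset, $T$ is the only solution in $\alpha$, and $T$ is a smooth K\"ahler form on $X_\reg\setminus N$. Moreover, with $\sup\varphi=0$,
\begin{equation}\label{loglog}
\varphi\geq-C\log\big(2+|\log\dist(\cdot,N)|\big).
\end{equation}
\end{theorem}

A $J$-positive pair has $N=\emptyset$, so we obtain the following.

\begin{corollary}
Conjecture \ref{conj} holds, and the solution is smooth on $X_\reg$.
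\end{corollary}

One might hope that every $J$-nef pair has a bounded solution. This is false, and the rate in (\ref{loglog}) cannot be improved.

\begin{theorem}\label{main2}
For every $n\geq2$ there is a $J$-nef pair on a projective manifold of dimension $n$ such that $N$ is a curve and, for all K\"ahler forms $\omega\in\alpha$ and $\chi\in\beta$, the solution satisfies
$$\varphi\leq C-C^{-1}\log\big(2+|\log\dist(\cdot,N)|\big).$$
\end{theorem}

Song also suggested that his criterion should remain valid for a semi-positive class $\beta$ with $\alpha^{n-1}\cdot\beta>0$. One more condition is needed. Write $P_k(A)$ for the sum of the $k$ largest eigenvalues of $\chi$ with respect to $A$, so that (\ref{cone}) reads $P_{n-1}(A)<c$.

\begin{theorem}\label{main3}
Let $X$ be a compact analytic subset of dimension $n\ge2$ in a K\"ahler space $(\cM,\omega)$. Let $\chi\in\beta$ be a smooth semi-positive form on $\cM$, and let $c>0$ be such that $J(Y)\geq0$ for each $n$-dimensional component $Y$ of $X$. The following conditions are equivalent.
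\begin{enumerate}
\item $J(Z)>0$ for all irreducible $Z\subset X$ with $\dim Z<n$, and $J(Y)+\beta^n\cdot Y>0$ for each $n$-dimensional component $Y$.
\item There are $\delta>0$ and a smooth function $u$ near $X$ in $\cM$ such that $\omega+\ddc u\geq\delta\omega$ and $P_{n-1}(\omega+\ddc u)\leq c-\delta$.
\end{enumerate}
\end{theorem}

For $\cM$ smooth, $\chi$ K\"ahler and $c=n$, this is \cite[Theorem 1.1]{So}. The last condition in (1) is not automatic. On a two-dimensional torus without curves, take $c=2$ and let $\chi$ be the multiple of $\sqrt{-1}dz_1\wedge d\bar z_1$ with $\alpha\cdot\beta=\alpha^2$. There are no curves to test, but $(2\alpha-\beta)^2=0$, so (2) fails.

As in \cite{DP, ChG, So}, we argue by induction on the dimension of subvarieties. The new point is to carry a quantitative statement through the induction. Near each subvariety we construct subsolutions with error $t$ on a tube of radius $e^{-C/t}$, which change by a bounded amount when $t$ is halved. Gluing over all dyadic scales then gives (\ref{loglog}). The main difficulty is that the solutions on different null subvarieties need not agree where these meet, and their difference may be unbounded. We correct it by an obstacle problem, using the fact that poles along null divisors, or in codimension two, affect the intersection numbers only to second order.

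Several tools come from earlier work. We use G. Chen's existence theorem for the twisted equation, but no earlier numerical criterion for the $J$-equation. Liu \cite{L2} showed that Bergman approximation preserves subsolutions, and he used Lamari's duality for this equation. Fang-Ma \cite{FM} showed that the Kiselman-Legendre transform preserves subsolutions. We need these facts for degenerate $\chi$, so we include proofs. The removal of non-null components follows Collins-Tosatti \cite{CT}.

The paper is organized as follows. We formulate the inductive statement in \S2 and collect the regularization lemmas in \S3. Strict subsolutions with poles are constructed in \S4, and the induction is carried out in \S5 and \S6. Theorems \ref{main1} and \ref{main3} are proved in \S7, and Theorem \ref{main2} in \S8.

\section{Set-up}

Until the end of \S6, $X$ is a compact analytic subset of a reduced complex space $\cM$, possibly $\cM=X$. The form $\omega$ is K\"ahler and $\chi$ is semi-positive. This means that in local embeddings they have smooth strictly plurisubharmonic (psh), respectively psh, potentials. We fix $c>0$ and assume that
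\begin{equation}\label{hyp}
J(Z)\geq0,\qquad J(Z)+\beta^{\dim Z}\cdot Z>0\qquad\text{for all irreducible }Z\subset X .
\end{equation}
We shrink $\cM$ around $X$ without comment, and $\ddc=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. Pull-backs of forms, functions and subsets keep their names. Distances are locally comparable to Euclidean distances in local embeddings. Constants $C$ and terms $O(1)$ are independent of the small parameter $t$, unless we say otherwise.

For a coherent ideal $\cI$, let $q_\cI$ be a function obtained in the usual way by gluing the local functions $\log\sum|f_j|^2$, where the $f_j$ generate $\cI$, so that $\ddc q_\cI\geq-C\omega$. A function on a manifold has \emph{analytic singularities} if, for some $\cI$ and some rational $\lambda>0$, its difference with $\lambda q_\cI$ becomes smooth on every smooth modification principalizing $\cI$.

For a compact analytic set $S$ we put $\xi_S=-q_{\cI_S}$, normalized so that $\xi_S\geq1$, and $\xi_\emptyset=1$. By the Nullstellensatz and the \L ojasiewicz inequality, up to multiplicative constants,
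\begin{equation}\label{loj}
\xi_S\asymp1+|\log\dist(\cdot,S)|,\qquad \xi_{S\cup S'}\asymp\xi_S+\xi_{S'},\qquad \xi_{S\cap S'}\asymp\min(\xi_S,\xi_{S'}),
\end{equation}
and $\xi_S\circ\mu\asymp\xi_{\mu^{-1}(S)}$ for a proper holomorphic map $\mu$. A function $\psi$ is of \emph{log type along $S$} if $C^{-1}\xi_S-C\leq-\psi\leq C\xi_S$ on its domain.

Resolutions of subvarieties will be strict transforms under compositions of blow-ups $\cM'\to\cM$. If the centers lie over $S$, there is a function $q$, smooth off $S$, such that
\begin{equation}\label{blow}
-C\xi_S\leq q\leq0,\qquad \omega+\ddc q\ \text{ extends to a K\"ahler form on }\cM'.
\end{equation}

For semi-positive hermitian forms $A$ and $\chi$, let $P_k(A)$ be the supremum of $\sum_i\chi(e_i,\bar e_i)$ over all tuples of at most $k$ vectors whose Gram matrix for $A$ is at most the identity. For $A>0$ this agrees with the definition in \S1, and it is a convex increasing function of $A^{-1}$. In particular $P_\infty(A)=\tr_A\chi$. The function $P_k$ is convex, decreasing and lower semi-continuous in $A$. It is increasing and subadditive in $\chi$, and it does not increase under linear pull-back. We will use three elementary facts in dimension $m$.
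\begin{itemize}
\item[(P1)] If $P_k(A)\leq c'$, then $c'A^p-pA^{p-1}\wedge\chi\geq0$ for $p\leq k$.
\item[(P2)] If $A\geq t\theta>0$, changing $\chi$ by at most $\varepsilon\theta$ changes $P_k(A)$ by at most $m\varepsilon/t$.
\item[(P3)] If $A>0$, then $P_m(A)\leq P_{m-1}(A)+\chi(v,\bar v)/A(v,\bar v)$ for any $v\neq0$.
\end{itemize}
On a singular space, an inequality for smooth forms is required to hold after pull-back by every holomorphic map from a manifold. It suffices to check it in local embeddings.

\begin{definition}
Let $\theta\geq\omega$ be a reference form and $t\in\mathbb R$. We let $\cS^k_t(O;\theta)$ be the set of smooth functions $u$ on $O$ with
$$\omega+t\theta+\ddc u\geq0,\qquad P_k(\omega+t\theta+\ddc u)\leq c+t ,$$
and we write $\cS^k_t(O)$ when $\theta=\omega$. On a K\"ahler manifold $(Y,\theta)$ mapping to $\cM$, we let $\cW^k_t(Y)$ be the set of quasi-psh functions $u$ such that $T=\omega+t\theta+\ddc u\geq0$ and its absolutely continuous part satisfies $P_k(T_\ac)\leq c+t$ almost everywhere.
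\end{definition}

The last condition has a linear description. For an $(m-1,m-1)$-form $\Omega\geq0$ on an $m$-dimensional manifold, put pointwise
$$H_k(\Omega)=\inf_{A>0}P_k(A)\,A\wedge\Omega .$$
This is concave and homogeneous in $\Omega$. By convex separation, a positive current $T$ satisfies $P_k(T_\ac)\leq c'$ almost everywhere if and only if
\begin{equation}\label{dual}
c'\int T\wedge\Omega\geq\int H_k(\Omega)\qquad\text{for all test forms }\Omega\geq0 .
\end{equation}

We write $\rmax_\varepsilon$ for the regularized maximum, and $\rmax=\rmax_1$. It lies between $\max$ and $\max+\varepsilon$, and it ignores any argument which is smaller than another one by more than $2\varepsilon$.

\begin{lemma}\label{rules}
The following hold.
\begin{enumerate}
\item The sets $\cS^k_t$ increase with $t$, and $\lambda\cS^k_t+(1-\lambda)\cS^k_{t'}\subset\cS^k_{\lambda t+(1-\lambda)t'}$ for $\lambda\in[0,1]$. If $\ddc q\geq-s\theta$ with $s\ge0$, then $\cS_t^k+q\subset\cS^k_{t+s}$. The same holds for $\cW^k_t$.
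\item The set $\cS^k_t$ is stable under regularized maxima. The set $\cW^k_t$ is stable under maxima, $L^1$ limits, and regularized suprema of families bounded above.
\item Fix finitely many open sets $B_a'\Subset B_a$. If $O\subset\bigcup B_a'$ and the functions $u_a\in\cS^k_t(B_a\cap O;\theta)$ differ by at most $\varepsilon$ on overlaps, then there is $u\in\cS^k_{t+C\varepsilon}(O;\theta)$ with $|u-u_a|\leq C\varepsilon$. Here $C$ depends only on the cover and $\theta$. The same holds for $\cW^k_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from convexity and monotonicity. The Hessian of a regularized maximum dominates a convex combination of the Hessians. Almost everywhere, $(\ddc\max(u,v))_\ac$ dominates $(\ddc u)_\ac$ on $\{u\geq v\}$ and $(\ddc v)_\ac$ on $\{u<v\}$. Together with (\ref{dual}) and Choquet's lemma, this gives (2). For (3), take cut-off functions $\tau_a$ supported in $B_a$ and equal to $1$ on $B'_a$, and let $u$ be $\rmax_\varepsilon$, or the maximum, of the functions $u_a+4\varepsilon\tau_a$.
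\end{proof}

In the next definition, and whenever we speak of families, $t$ runs through the sufficiently small powers of $1/2$.

\begin{definition}
A family of functions $f_t$ is \emph{tame} if there is $C$ such that $|f_t|\leq C\log(1/t)$ and
$$|f_t(x)-f_{t'}(y)|\leq C\qquad\text{for } t'\in\{t,t/2\},\quad \dist(x,y)\leq e^{-C/t},$$
whenever both values are defined. A \emph{barrier} for $S$ is a tame family $b_t\in\cS^\infty_t(\{\xi_S>C/t\})$ on tubes around $S$ in $\cM$.
\end{definition}

Sections 3 to 6 prove the following statement by induction on $\dim S$.

\begin{theorem}\label{barrier}
Under the assumption (\ref{hyp}), every closed analytic subset $S\subset X$ has a barrier.
\end{theorem}

There is nothing to prove if $S$ is empty. If $S$ is finite, we take $b_t=\Lambda|z|^2$ in local embeddings, with $\Lambda$ large.

\section{Local regularization}

In this section we prove three regularization lemmas. We let $(Y,\theta)$ be a compact K\"ahler manifold of dimension $m$ mapping to $\cM$. The first lemma is Liu's refinement \cite{L2} of Demailly's theorem \cite{De}.

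\begin{lemma}\label{berg}
Let $u\in\cW^k_t(Y)$ and $\varepsilon>0$. There is a function with analytic singularities which belongs to $\cS^k_{t+\varepsilon}(\,\cdot\,;\theta)$ off its poles, and which has poles only at points where $u$ has positive Lelong number.
\end{lemma}

\begin{proof}
Cover $Y$ by small coordinate balls $B_a$, and write $\omega+(t+\varepsilon/2)\theta=\ddc p_a$ near $\overline{B_a}$. By (P2), we may assume that $\phi=u+p_a$ satisfies $P_k((\ddc\phi)_\ac)\leq c+t+\varepsilon/2$ with $\chi$ replaced by a constant form $\chi_a\geq\chi$. Let $K_a$ be the Bergman kernel of $B_a$ for the weight $e^{-l\phi}$. We claim that $l^{-1}\log K_a(x,x)$ satisfies the same bound wherever it is finite.

The kernels converge when $\phi$ is approximated by its convolutions. So we may assume that $\phi$ is smooth and strictly psh. Fix $x$, let $e=K_a(\cdot,x)/K_a(x,x)^{1/2}$, and let $\zeta$ be an affine holomorphic function vanishing at $x$. The extremal description of the Bergman metric $B=\sqrt{-1}\partial\bar\partial\log K_a$, tested on $\zeta e$, gives $|d\zeta|^2_{B(x)}\leq\|\zeta e\|^2$. By the reproducing property, $\bar\zeta e$ is orthogonal to the Bergman space. H\"ormander's estimate therefore gives
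$$|d\zeta|^2_{B(x)}\leq\|\bar\zeta e\|^2\leq\int_{B_a}|d\zeta|^2_{l\sqrt{-1}\partial\bar\partial\phi}\,|e|^2e^{-l\phi}.$$
Thus $(B(x)/l)^{-1}$ is at most an average of $(\sqrt{-1}\partial\bar\partial\phi)^{-1}$, and the claim follows.

By localization of Bergman kernels, the functions $l^{-1}\log K_a-p_a$ differ by $o(1)$ as $l\to\infty$, uniformly on the overlaps of slightly smaller balls \cite[\S3]{De}. They have analytic singularities defined by the multiplier ideal of $lu$. We conclude by Lemma \ref{rules}(3) and Skoda's integrability theorem.
\end{proof}

The second lemma is a quantitative extension result. It uses the comparison of local convolutions from B\l ocki-Ko\l odziej \cite{BK}. In this lemma only, $\omega$ may be any smooth form with local potentials, and $\theta$ need not dominate it.

\begin{lemma}\label{ext}
Let $W$ be a compact submanifold of a K\"ahler space $(\cM',\theta)$ mapping to $\cM$, and let $\Lambda\geq1$. There is $C$ with the following property for all small $t>0$. If $u\in\cW^k_t(W)$ has oscillation at most $\Lambda$ on all balls of radius $e^{-\Lambda/t}$, then there is
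$$\tilde u\in\cS^k_{Ct}(\{\xi_W>C/t\};\theta)$$
with $|\tilde u(x)-u(y)|\leq C$, where $y$ is any point of $W$ nearest to $x$.
\end{lemma}

\begin{proof}
Let $r=e^{-2\Lambda/t}$. Cover $W$ by finitely many local embeddings of $\cM'$ in which all our forms extend, with coordinates $(z,w)$ such that $W=\{w=0\}$. Let $u_r(z)$ be the convolution of $u$ at scale $r$, and put
$$u_a=u_r(z)+tr^{-2}|w|^2 .$$
By (P2) and Jensen's inequality, $A=(\omega+3t\theta)|_W+\ddc u_r$ satisfies $A\geq t\theta$ and $P_k(A)\leq c+2t$. On $\{|w|\leq r\}$, the Cauchy-Schwarz inequality gives
$$\omega+5t\theta+\ddc u_a\geq A\oplus\frac t{2r^2}\ddc|w|^2,\qquad \chi\leq(\chi+t^2\theta)|_W\oplus\frac C{t^2}\ddc|w|^2 .$$
Hence $u_a\in\cS^k_{Ct}$ there. For large $C$, the tube $\{\xi_W>C/t\}$ lies in $\{|w|\leq r\}$ in every chart.

It remains to compare the charts. Let $s(\rho)$ be the supremum of the psh function $v=u+C|z|^2$ on the ball of radius $\rho$ around a given point. It is convex in $\log\rho$, and it varies by at most $\Lambda+1$ for $\rho\leq\sqrt r/C$. Thus $s(Rr)-s(r)\leq C_Rt$ for each fixed $R\geq1$. Apply the submean inequality to $v-s(3r)\le0$ on the ball of radius $2r$ around a point where $s(r)$ is attained. This shows that the convolution $v_r$ is within $Ct$ of $s(3r)$. So $u_r$ is within $C_Rt$ of the supremum of $u$ on the ball of radius $Rr$.

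The projections of a point of the tube to $W$ in two charts are at distance at most $Cr$. Therefore $|u_a-u_b|\leq Ct$, and Lemma \ref{rules}(3) applies.
\end{proof}

The third lemma is a form of Kiselman's minimum principle \cite{Ki}; compare \cite{FM}.

\begin{lemma}\label{kis}
Let $t>0$ be small, $0<r_0\leq e^{-1/t}$, and let $v\in\cW^m_t(Y)$ be bounded. There is $u\in\cW^m_{Ct}(Y)$ with
\begin{equation}\label{kl}
\Big|u(x)-\inf_{0<r<r_0}\Big(\sup_{B(x,r)}v+t\log\frac{r_0}r\Big)\Big|\leq Ct ,
\end{equation}
where $C$ is independent of $v$, $r_0$ and $t$.
\end{lemma}

\begin{proof}
In a chart write $\omega+2t\theta=\ddc p$ and $\phi=v+p$. For $\operatorname{Re}\tau<\log 2r_0$ put
$$F(z,\tau)=\sup_{|\zeta|\leq1}\phi(z+e^\tau\zeta)+|e^\tau| .$$
For fixed $\zeta$, use the coordinates $y=z+e^\tau\zeta$ and $w=e^\tau$. The Hessian of $\phi(y)+|w|$ is block diagonal, and its second block is at least $1/(Cr_0)$. By (P2), the trace of the form $\chi(z)$ with respect to this Hessian is almost everywhere at most $c+t+Cr_0/t\leq c+2t$. The trace of $\theta(z)$ is at most $C/t$. As in Lemma \ref{rules}(2), the psh function $F$ satisfies the same two bounds. Also, $F$ is independent of $\operatorname{Im}\tau$. Let
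$$G(z)=\inf_{\operatorname{Re}\tau<\log r_0}\big(F(z,\tau)+t(\log r_0-\operatorname{Re}\tau)\big).$$

Replace $F$ for the moment by its convolution at scale $\varepsilon$ plus $\varepsilon/(\log r_0-\operatorname{Re}\tau)$. The infimum is then attained at a nondegenerate interior minimum, and the Hessian of $G$ is the Schur complement of the Hessian of $F$. Its inverse is the $z$-block of the inverse Hessian of $F$, so $P_m(\ddc G)\leq c+3t$ for small $\varepsilon$. Taking the decreasing limit as $\varepsilon\to0$, we get $G-p\in\cW^m_{3t}$ in the chart.

Shrinking the radii by a bounded factor costs $O(t)$ in these infima. So each $G-p$ satisfies (\ref{kl}), and Lemma \ref{rules}(3) applies.
\end{proof}

\section{The twisted $J$-equation}

In this section we construct strict subsolutions with poles. We rely on the following theorem of G. Chen \cite{ChG}, which is also the input of \cite[\S4]{So}. It is elementary for $m=1$.

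\begin{theorem}\label{chen}
Let $(Y,\chi)$ be a compact connected K\"ahler manifold of dimension $m$, let $c'>0$, and let $\gamma$ be a class containing a K\"ahler form with $P_{m-1}<c'$. If $f\in C^\infty(Y)$ satisfies
$$f>-\frac1{2m(c')^{m-1}},\qquad \int_Yf\chi^m=c'\gamma^m-m\gamma^{m-1}\cdot[\chi]\geq0,$$
then there is a K\"ahler form $A\in\gamma$ with $\tr_A\chi+f\chi^m/A^m=c'$ and $P_{m-1}(A)<c'$.
\end{theorem}

The next proposition replaces the mass concentration of \cite{ChG, So}. Its proof adapts the argument of Chiose \cite{Chi} and Popovici \cite{Po} for the Monge-Amp\`ere equation.

\begin{proposition}\label{big}
Let $(Y,\theta)$ be a compact connected K\"ahler manifold of dimension $m$, let $\chi\in\beta$ be semi-positive, and let $c'>0$. Suppose that for every $\varepsilon>0$ the class $\gamma_\varepsilon=\gamma+\varepsilon[\theta]$ contains a smooth semi-positive form with $P_{m-1}\leq c'+\varepsilon$. Put $a=c'\gamma^m-m\gamma^{m-1}\cdot\beta$, and assume either that
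$$k=m,\quad a>0,\qquad\text{or that}\qquad k=m-1\geq1,\quad a\geq0,\quad a+\beta^m>0 .$$
Then $\gamma$ contains a closed positive current $T$ with $P_k(T_\ac)\leq c''$ almost everywhere, for some $c''<c'$.
\end{proposition}

\begin{proof}
Let $c_\varepsilon=c'+\varepsilon$ with $0<\varepsilon<1$. The derivative of $c_\varepsilon\gamma_\varepsilon^m-m\gamma_\varepsilon^{m-1}\cdot\beta$ in $\varepsilon$ is
$$\gamma_\varepsilon^m+m[\theta]\cdot\big(c_\varepsilon\gamma_\varepsilon^{m-1}-(m-1)\gamma_\varepsilon^{m-2}\cdot\beta\big),$$
which is positive by (P1). So $c_\varepsilon\gamma_\varepsilon^m>m\gamma_\varepsilon^{m-1}\cdot\beta$. Also $\gamma_\varepsilon$ contains a K\"ahler form with $P_{m-1}<c_\varepsilon$. Both strict inequalities persist when $\chi$ is replaced by $\chi_\varepsilon=\chi+\sigma\theta$, with $\sigma\in(0,\varepsilon)$ small.

Put $\kappa=0$ if $k=m$, and $\kappa=(4m)^{-1}(c'+1)^{1-m}$ otherwise. Let $F$ be any smooth positive volume form of mass
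$$a_\varepsilon=c_\varepsilon\gamma_\varepsilon^m-m\gamma_\varepsilon^{m-1}\cdot[\chi_\varepsilon]+\kappa[\chi_\varepsilon]^m .$$
Theorem \ref{chen} gives $A\in\gamma_\varepsilon$ with $\tr_A\chi_\varepsilon+(F-\kappa\chi_\varepsilon^m)/A^m=c_\varepsilon$. If $\kappa>0$, all eigenvalues of $\chi_\varepsilon$ with respect to $A$ are less than $c_\varepsilon$, so $\kappa\chi_\varepsilon^m/A^m$ is at most the smallest one. In both cases $P_k(A)\leq c_\varepsilon-F/A^m$.

Let $\Omega>0$ be a smooth $(m-1,m-1)$-form with $\ddc\Omega=0$, and write $H=H_k(\Omega)$. Then $H\leq(c_\varepsilon-F/A^m)A\wedge\Omega$. Hence
$$c_\varepsilon\int A\wedge\Omega\geq\int H+\frac1{c_\varepsilon}\int\frac{F}{A^m}H\geq\int H+\frac{(\int\sqrt{FH})^2}{c_\varepsilon\gamma_\varepsilon^m}.$$
The left side does not depend on $F$. If $\int H>0$, let $F$ tend to $a_\varepsilon H/\int H$ in $L^1$, and then let $\varepsilon\to0$. Since $a_\varepsilon\to a+\kappa\beta^m>0$, we find $c''\in(0,c')$, independent of $\Omega$, with
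$$c''\,\gamma\cdot\Omega\geq\int H_k(\Omega).$$
This also holds if $\int H=0$.

The right side is concave and homogeneous on the open cone of all positive forms. By the Hahn-Banach theorem, $\Omega\mapsto\gamma\cdot\Omega$ extends from $\ker\ddc$ to a linear functional $T$ satisfying this inequality on the whole cone. Then $T$ is a positive current. It lies in $\gamma$ by the duality of Bott-Chern and Aeppli cohomology, as in \cite{La}. We conclude by (\ref{dual}).
\end{proof}

\begin{lemma}\label{cusp}
Let $Z\subset X$ be irreducible of dimension $m$. If $m\geq1$, suppose that $\cS^{m-1}_t(Z)\neq\emptyset$ for all $t>0$. Let $k=\infty$ if $Z$ is not null, and let $k=m-1$ if $Z$ is null and $m\geq2$. Then there is an analytic set $E_Z\subsetneq Z$ with the following property. For every analytic $E\subset X$ containing $E_Z$ but not $Z$, there are $R,\delta>0$ and a function
$$e\in\cS^k_{-\delta}(\{\xi_Z>R\xi_E\}\setminus E)$$
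of log type along $E$. Its domain is a neighborhood of $Z\setminus E$ in $\cM$.
\end{lemma}

\begin{proof}
For a point take $e=\Lambda|z|^2$. Otherwise let $Y\subset\cM_1$ be a resolution of $Z$, and let $\theta\geq\omega$ be a K\"ahler form on $\cM_1$. By (\ref{hyp}), Proposition \ref{big} applies to $\gamma=\alpha$ on $Y$ with $c'=c$. Take a convex combination of the resulting current with the K\"ahler current from (\ref{blow}), giving small weight to the latter. This produces an element of $\cW^k_{-2\sigma}(Y)$ for some $\sigma>0$. Lemma \ref{berg} gives $u\in\cS^k_{-\sigma}(\,\cdot\,;\theta)$ with the analytic singularities of $\lambda q_\cI$. We regard $\cI$ as an ideal on $\cM_1$ containing the ideal of $Y$.

Blow up $\cI$ and resolve the strict transform of $Y$. We obtain $W\subset\cM'$, where $\cM'\to\cM$ is an isomorphism off an analytic set $E_Z\subsetneq Z$. Let $\theta'=\theta+\ddc q'$ be a K\"ahler form on $\cM'$ as in (\ref{blow}), and put $q=\lambda q_\cI+\sigma q'$. Then $\eta=\omega+\ddc q-\sigma\theta'$ extends to a smooth form on $\cM'$. The function $v=u-\lambda q_\cI$ is smooth on $W$, and
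$$\eta+\ddc v=\omega-\sigma\theta+\ddc u .$$

Apply Lemma \ref{ext} to $v$, with $(\eta,c-\sigma,\theta')$ in place of $(\omega,c,\theta)$ and with a fixed small $t$. We obtain a bounded function $\tilde v$ on some $\{\xi_W>L\}$ such that $\tilde v+q\in\cS^k_{-2\delta}$ off $E_Z$, for some $\delta>0$. Take $e=\tilde v+q-\sigma'\xi_E$ with $\sigma'>0$ small. Since $\xi_Z\leq C(\xi_W+\xi_E)$, it is defined on the required set when $R$ is large.
\end{proof}

\begin{proposition}\label{null}
Assume that Theorem \ref{barrier} holds in dimensions less than $m$, and let $Z\subset X$ be irreducible of dimension $m\geq1$.
\begin{enumerate}
\item $\cS^{m-1}_t(Z)\neq\emptyset$ for every $t>0$.
\item The union $N_Z$ of the null subvarieties $Z'\subsetneq Z$ is a proper analytic subset of $Z$ whose components are null. There are $\delta>0$ and $\psi_Z\in\cS^{m-1}_{-\delta}(Z\setminus N_Z)$ of log type along $N_Z$.
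\end{enumerate}
\end{proposition}

\begin{proof}
For $m=1$ the zero function works. Let $m\geq2$. By induction the proposition holds in lower dimensions.

(1) Let $t_0$ be the infimum of those $t>0$ for which $\cS^{m-1}_t(Z)\neq\emptyset$. It is finite, since $0\in\cS_t^{m-1}(Z)$ for large $t$. Suppose $t_0>0$. Apply Lemma \ref{cusp} with $((1+t_0)\omega,c+t_0)$ in place of $(\omega,c)$. We get $e\in\cS^{m-1}_{t_0-\delta}(Z\setminus E_Z)$ tending to $-\infty$ along $E_Z$. Let $b_t$ be a barrier for $E_Z$, and fix a small $t<t_0$. For large $A$, the function $\rmax(e,b_t-A)$ equals $e$ near the boundary of the domain of $b_t$. It therefore defines an element of $\cS^{m-1}_{\max(t,t_0-\delta)}(Z)$, which is a contradiction.

(2) By (1), Lemma \ref{cusp} and the Noetherian property, there is a minimal analytic set $S\subsetneq Z$ for which some $\psi\in\cS^{m-1}_{-\delta}(Z\setminus S)$ of log type along $S$ exists, with $\delta>0$.

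Suppose that a component $Z'$ of $S$ is not null. Let $E$ be the union of $E_{Z'}$ and the other components of $S$, and take $e$ and $R$ from Lemma \ref{cusp} for $Z'$. Put
$$\psi_\lambda=(1-\lambda)w+\lambda\psi\in\cS^{m-1}_{-\lambda\delta/2}(Z\setminus S),\qquad w\in\cS^{m-1}_{\lambda\delta/2}(Z).$$
On $\{\xi_{Z'}\leq2R\xi_E\}$ we have $\xi_S\leq C\xi_E$. So $\psi_\lambda\geq-C\lambda\xi_E-C_\lambda>e-A+2$ on the part of this set where $e$ is defined, provided $\lambda$ is small and then $A$ is large. Hence $\rmax(\psi_\lambda,e-A)$, extended by $\psi_\lambda$, lies in $\cS^{m-1}_{-\delta'}(Z\setminus E)$ for some $\delta'>0$. It is of log type along $E$, which contradicts minimality. Thus all components of $S$ are null.

Now let $Z'\subsetneq Z$ be irreducible of dimension $p\geq1$ with $Z'\not\subset S$. Fix a nonempty open set $O\Subset Z'_\reg\setminus S$. For $w\in\cS^{m-1}_t(Z)$ and large $A$, the function $u=\rmax(\psi,w-A)\in\cS^{m-1}_t(Z)$ equals $\psi$ on $O$. Let $B=(1+t)\omega+\ddc u$. The form $(c+t)B^p-pB^{p-1}\wedge\chi$ is nonnegative on $Z'$, and it is at least $\delta^{p+1}\omega^p$ on $O$. Integrating and letting $t\to0$ gives $J(Z')>0$. Hence $S=N_Z$.
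\end{proof}

\section{Gluing argument}

In this section we reduce Theorem \ref{barrier} to a statement on a resolution. We begin by gluing over all dyadic scales.

Let $b_t$ be a barrier for $E$, defined on $\{t\xi_E>C_0\}$ for $t\leq t_1$. For $K>0$ define
\begin{equation}\label{model}
\ell_t(x)=b_s(x)+K\log s,
\end{equation}
where $s=s(x)$ is the smallest power of $1/2$ in $[t,t_1]$ with $s\xi_E(x)>C_0$. If there is no such $s$, put $\ell_t(x)=0$. By (\ref{loj}), $s(x)$ changes by a bounded factor when $t$ is halved or $x$ moves by $e^{-C/t}$. So the family $\ell_t$ is tame. For large $K$ it satisfies
\begin{equation}\label{modelbd}
-C\log\min(\xi_E,1/t)-C\leq\ell_t\leq C .
\end{equation}

\begin{lemma}\label{scales}
Let $Y$ be a complex space mapping to $\cM$, let $O\subset Y\setminus E$ be open, and let $\psi\in\cS^k_{-\delta}(O)$ be of log type along $E$. For every sufficiently large $K$ there is a family
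$$w_t\in\cS^k_t(O\cup\{\xi_E>C/t\}),\qquad |w_t-\ell_t|\leq C .$$
\end{lemma}

\begin{proof}
Fix a power $s_0\leq\min(t_1,\delta)$ of $1/2$. For dyadic $s\in[t,s_0]$ put
$$f_s=(1-s/\delta)b_s+(s/\delta)\psi+K\log s\qquad\text{on }O\cap\{s\xi_E>C_0\}.$$
Then $f_s\in\cS^k_0$. Since $sb_s$ is bounded,
\begin{equation}\label{fs}
-Cs\xi_E-C\leq f_s-b_s-K\log s\leq-C^{-1}s\xi_E+C,
\end{equation}
with $C$ independent of $K$. Let $w_t$ be the regularized maximum of all the $f_s$, of $\psi+A$ on $O$, and of $b_t+K\log t-K$ on $O\cap\{t\xi_E>C_0\}$.

On the shell $C_0<s\xi_E<2C_0$ we have $f_{2s}\geq f_s+K\log2-C$ if $s<s_0$. So $f_s$ is ignored there when $K$ is large. In the same way $f_t$ dominates $b_t+K\log t-K$ on the shell for $s=t$, and $\psi+A$ dominates $f_{s_0}$ on the shell for $s=s_0$ when $A$ is large. Hence $w_t\in\cS^k_t(O)$.

We now fix $K$ and $A$. At a point $x$ with $s=s(x)\leq s_0$, tameness and (\ref{fs}) give
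$$f_{2^is}\leq\ell_t+C(i+1)-C^{-1}2^is\xi_E\quad(i\geq0),\qquad \psi+A\leq\ell_t+C-C^{-1}\xi_E .$$
Thus $w_t\leq\ell_t+C$. The reverse bound comes from $f_s$ if $s>t$, because then $s\xi_E\leq2C_0$. It comes from $b_t+K\log t-K$ if $s=t$. At all other points $\xi_E$, $w_t$ and $\ell_t$ are bounded. Finally, the displayed inequalities show that $w_t=b_t+K\log t-K$ where $t\xi_E$ is large. This formula extends $w_t$ to $\{\xi_E>C/t\}$.
\end{proof}

We now set up the induction step. Let $\dim S=m\geq1$, and assume Theorem \ref{barrier} in lower dimensions. Let $S'$ be the union of $S_\sing$, the components of $S$ of dimension less than $m$, and the sets $N_Z$ for the $m$-dimensional components $Z$. Choose blow-ups $\mu:\cM'\to\cM$ with centers over $S'$ such that the strict transform $W$ of these components is smooth, and $S'$ pulls back to a simple normal crossing divisor on $W$. Let $\theta\geq\omega$ be a multiple of the K\"ahler form (\ref{blow}).

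Let $\Gamma_j$ be the $(m-1)$-dimensional components of $S'$ which are not null. Let $E\subset S'$ be the union of
\begin{itemize}
\item the other components of $S'$ and the sets $N_Z$;
\item the sets $E_{\Gamma_j}$ from Lemma \ref{cusp} and the intersections $\Gamma_i\cap\Gamma_j$ for $i\ne j$;
\item the set of points over which $W\to S$ has a positive-dimensional fiber.
\end{itemize}
The sets in the last two items have dimension at most $m-2$. Therefore $S'=E\cup\bigcup\Gamma_j$, and
\begin{equation}\label{cheap}
\text{every $(m-1)$-dimensional component of $E$ is null.}
\end{equation}
We define $\ell_t$ by (\ref{model}), using a barrier for $E$ and a sufficiently large $K$. The next proposition is proved in \S6.

\begin{proposition}\label{key}
There is a tame family $V_t\in\cW^m_{Ct}(W)$ with $|V_t-\ell_t|\leq C$ on $\{t\xi_{S'}\geq1\}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{barrier}, assuming Proposition \ref{key}]
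For large $R$, the sets $\{\xi_{\Gamma_j}>R\xi_E\}\setminus E$ are disjoint by (\ref{loj}). On their union, apply Lemma \ref{scales} to the functions given by Lemma \ref{cusp}. Since $\xi_{S'}\leq C(\xi_E+\sum\xi_{\Gamma_j})$, we obtain
$$b'_t\in\cS^\infty_t(\{t\xi_{S'}>C_1\}),\qquad b_t'=\ell_t+O(1).$$

Next we extend $V_t$ by Lemma \ref{ext}, noting that $P_m=P_\infty$ on $W$. We get $\tilde V_t\in\cS^\infty_{Ct}(\{\xi_W>C/t\};\theta)$. After shrinking this tube and enlarging $C_1$, the family $\tilde V_t$ is tame on $\cM'$, and $\tilde V_t=\ell_t+O(1)$ where $t\xi_{S'}>C_1$. With $q$ from (\ref{blow}) and a suitable constant $C'$, the function
$$e_t=\tilde V_t+C'tq-t\xi_{S'}$$
belongs to $\cS^\infty_{Ct}$ off $S'$, now with the reference form $\omega$. Where both are defined,
$$-C-Ct\xi_{S'}\leq e_t-b'_t\leq C-t\xi_{S'} .$$

Choose $A$ so that $e_t>b_t'-A+2$ for $C_1<t\xi_{S'}<2C_1$. Then choose $C_2>2C_1$ so that $e_t<b_t'-A-2$ for $t\xi_{S'}>C_2$. Let $L>2C_2$ be a large constant. Since $\xi_S\leq C(\xi_W+\xi_{S'})$, there is $C_3$ such that $e_t$ is defined on $\{t\xi_S>C_3\}\cap\{t\xi_{S'}\leq L\}$. Hence
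$$b_t=\rmax(e_t,b_t'-A)$$
defines an element of $\cS^\infty_{Ct}(\{t\xi_S>C_3\})$. It is understood to be $e_t$ for $t\xi_{S'}\leq C_1$ and $b'_t-A$ for $t\xi_{S'}>C_2$.

It remains to check tameness. We have $b_t=\ell_t+O(1)$ on $\{t\xi_{S'}>C_1\}$ and $b_t=\tilde V_t+O(1)$ on $\{t\xi_{S'}\leq L\}$. If $L$ is large, any two values that must be compared are covered by the same one of these descriptions. In the second case we use the \L ojasiewicz inequality
$$\dist_{\cM'}(x,y)\,\dist(\mu(x),S')\leq C\dist(\mu(x),\mu(y))^{1/C},$$
which holds because the left side vanishes wherever the right side does. It shows that on $\{t\xi_{S'}\leq L\}$, tameness on $\cM'$ implies tameness on $\cM$. So $b_t$ is tame. Replacing $t$ by a fixed small multiple of itself gives a barrier for $S$.
\end{proof}

\section{An obstacle problem}

In this section we prove Proposition \ref{key}. We work on one component $Y$ of $W$, lying over a component $Z$ of $S$. If $m=1$, then $E=\emptyset$ and $\ell_t=0$. Since $J(Z)\geq0$, there is a smooth $u$ on the curve $Y$ with $c(\omega+\ddc u)\geq\chi$, and we take $V_t=u$. From now on $m\geq2$.

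\begin{lemma}\label{psi}
There are $\delta>0$, a neighborhood $U=\{\xi_{S'}>L\}$ of $S'$ in $Y$, and a function $\psi$ of log type along $E$ with
$$\psi\in\cS^{m-1}_{-\delta}(Y\setminus E;\theta),\qquad \psi\in\cS^m_{-\delta}(U\setminus E;\theta).$$
\end{lemma}

\begin{proof}
A nef and big class on a compact K\"ahler manifold contains a K\"ahler current with analytic singularities which is smooth off the union of the positive-dimensional subvarieties of volume zero \cite{Bo, CT}. For $\alpha$ on $Y$, this union lies over $E$. Let $\omega+\ddc q$ be such a current, and take $\psi_Z$ from Proposition \ref{null}. For $0<\sigma'\ll\sigma\ll1$, the function $\psi_Z+\sigma q-\sigma'\xi_E$ is of log type along $E$ and lies in $\cS^{m-1}_{-3\delta}(Y\setminus E;\theta)$ for some $\delta>0$.

Let $s_i$ be sections defining the smooth components of the divisor $S'\subset Y$, and put $p=\sum(|s_i|^2+\varepsilon)^{1/2}$. Each term has $\ddc\geq-C\theta$ uniformly in $\varepsilon$. At every point of $S'$, the form $\ddc p$ has an eigenvalue at least $C^{-1}\varepsilon^{-1/2}-C$. Add a fixed small multiple of $p$, take $\varepsilon$ small, and use (P3).
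\end{proof}

The next lemma is where (\ref{cheap}) is used. Its point is that the error is the \emph{product} of the two pole orders.

\begin{lemma}\label{wells}
There is $C$ such that for all rational $0<a_1\leq a_2\leq1/C$ there is $v\in\cW^m_{Ca_1a_2}(Y)$ with
$$\sup_Y v=0,\qquad v\leq C-C^{-1}\min(a_1\xi_{S'},a_2\xi_E).$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{berg} to $\psi$ with $\varepsilon=\delta/2$, and subtract a small rational multiple of $\xi_{S'}$, respectively $\xi_E$. We obtain functions $\psi_1,\psi_2$ with analytic singularities, of log type along $S'$, respectively $E$, which lie in $\cS^{m-1}_0$ off their poles. On a fixed modification $Y'$ their singularities are given by $\mathbb Q$-divisors $D_1,D_2$ whose sum has simple normal crossing support. On a further modification $Y''$, depending on $a_1$ and $a_2$, one of $a_1D_1$ and $a_2D_2$ is locally at most the other. Let $D$ be their minimum there.

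Put $t=a_1a_2$ and take $w\in\cS^{m-1}_t(Z)$. The function
$$\rmax\big((1-a_1)w+a_1\psi_1,\ (1-a_2)w+a_2\psi_2\big)$$
has logarithmic singularities given by $D$, with smooth remainder. So $\gamma=(1+t)\alpha-D$ contains a smooth semi-positive form with $P_{m-1}\leq c+t$. In the same way, $\rmax(a_1\psi_1,a_2\psi_2)$ shows that $\nu=a_2\alpha-D$ is nef. Also $a_1\alpha-D=a_1(\alpha-D_1)+(a_1D_1-D)$ is pseudoeffective.

Expand $D^j=D\cdot(a_2\alpha-\nu)^{j-1}$, and use $0\le D\leq a_1\alpha$ and $0\le\nu\leq a_2\alpha$ against products of nef classes. We find that the intersection of $D^j$ with any monomial in $\alpha,\beta$ is $O(a_1a_2^{j-1})$ for $j\geq1$. Thus $\gamma^m\geq\alpha^m/2$ for small $a_2$, and
$$c\gamma^m-m\gamma^{m-1}\cdot\beta=J(Z)-mD\cdot\big(c\alpha^{m-1}-(m-1)\alpha^{m-2}\cdot\beta\big)+O(a_1a_2).$$
The push-forward of $D$ to $Z$ is supported in $E$, so the middle term vanishes by (\ref{cheap}). Hence Proposition \ref{big} applies on $Y''$ with $k=m$ and $c'=c+Ct$. Adding $[D]$ to the resulting current and pushing forward to $Y$, we obtain $v\in\cW^m_{Ct}(Y)$ with $\sup v=0$ and
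\begin{equation}\label{wellbd}
v\leq\max(a_1\psi_1,a_2\psi_2)+C_{a_1,a_2}.
\end{equation}

We claim that this constant can be chosen independently of $a_1,a_2$. Cover $Y'$ by unit polydiscs adapted to $D_1+D_2$. In each of them the maximum in (\ref{wellbd}) equals $g(\log|z_1|,\dots,\log|z_m|)$ up to a uniformly bounded term, where $g$ is homogeneous of degree one. Let $f(x)$ be the maximum of the psh function $v+C|z|^2$ on the torus $\{\log|z_i|=x_i\}$. Then $f$ is convex, $f(0)\leq C$, and $\limsup_{s\to\infty}f(sx)/s\leq g(x)$. So $f(x)\leq C+g(x)$, which proves the claim and the lemma.
\end{proof}

Lemma \ref{scales}, applied to $\psi$ on $U\setminus E$, gives $w_t\in\cS^m_t(U)$ with $w_t=\ell_t+O(1)$. For a large constant $K'$ we define the obstacle
$$h_t=\min\Big(0,\ w_t+K'\log^+\frac1{t\xi_{S'}}\Big)\ \text{ on }U,\qquad h_t=0\ \text{ on }Y\setminus U .$$
For small $t$ this is a tame family of continuous functions on $Y$. By (\ref{modelbd}), if $K'$ is large enough,
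\begin{equation}\label{obst}
h_t\geq-C\log\min(\xi_E,1/t)-C,\qquad \{h_t<0\}\subset\{t\xi_{S'}\geq C^{-1}\xi_E^{-1/2}\}.
\end{equation}
In particular $\psi\leq h_t+C$. We also have $w_t\leq h_t+C$ on $U$.

\begin{lemma}\label{below}
There are constants $C_*$ and $C$ such that for all small $t$ there is $v\in\cW^m_{C_*t}(Y)$ with $v\leq h_t$ and $\sup v\geq-C$.
\end{lemma}

\begin{proof}
Fix a large power $R_0$ of $2$, and let $R$ run through the powers of $2$ with $R_0\leq R\leq t^{-1/12}$. Let $v_R$ be given by Lemma \ref{wells} with $a_1=tR^6$ and $a_2=R^{-6}$. Let $v$ be the convex combination of the $v_R$ with weights proportional to $1/R$. These weights are at least $1/R$, so $v\leq v_R/R\leq0$. We have $v\in\cW^m_{Ct}(Y)$. Also $\sup v\geq-C$, because the $v_R$ are uniformly bounded in $L^1$.

It suffices to show that $v\leq h_t+C$. This is clear where $h_t=0$ or $\xi_E<R_0^8$. At any other point, take the largest of our $R$ with $R^8\leq\xi_E$. Then $a_2\xi_E\geq R^2$, and one of the following holds.
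\begin{itemize}
\item We have $\xi_E<(2R)^8$. Then $a_1\xi_{S'}\geq R^2/C$ by (\ref{obst}).
\item We have $1/t<(2R)^{12}$. Then $a_1\geq a_2/C$, and again $a_1\xi_{S'}\geq R^2/C$, since $\xi_E\leq C\xi_{S'}$.
\end{itemize}
In both cases $v\leq C-R/C$, while $h_t\geq-C\log R-C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We may assume $C_*\geq1$. Let $V_t$ be the largest element of $\cW^m_{C_*t}(Y)$ below $h_t$. It exists by Lemmas \ref{rules} and \ref{below}, and $\sup V_t\geq-C$.

\emph{Step 1: $V_t\geq\psi-C$.} Fix a large $\Lambda$. The $V_t$ are uniformly bounded in $L^1$. So there is $s$, independent of $t$, such that the open set $O=\{V_t<-s\}$ satisfies $2\Lambda^m\Vol(O)\le\Vol(Y)$. Use Yau's theorem \cite{Ya} to solve Monge-Amp\`ere equations in $[\theta]$ with smooth densities which are at most $\Lambda^m+1$ everywhere and at least $\Lambda^m$ on compact sets exhausting $O$. By the uniform estimate and the arithmetic-geometric mean inequality, a limit of the normalized solutions is a $\theta$-psh function $\rho$ with
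$$|\rho|\leq C,\qquad \tr_\theta(\theta+\ddc\rho)\geq m\Lambda\ \text{ on }O .$$

Put $f=\psi+\delta\rho-C$, with $C$ so large that $f\leq\min(h_t,-s)$. It is $\omega$-psh. If $\Lambda$ is large, (P3) gives $P_m((\omega+\ddc f)_\ac)\leq c$ almost everywhere on $O$. Since $\{V_t<f\}\subset O$, the function $\max(V_t,f)$ lies in $\cW^m_{C_*t}(Y)$ and below $h_t$. Hence $V_t\geq f$.

\emph{Step 2: comparison on $U$.} By Step 1, $V_t\geq-C$ on $\{\xi_{S'}\leq2L\}$. Let $u\in\cW^m_{C_*t}(U)$ satisfy $u\leq h_t+C$. For a larger constant $C'$, the function $\max(V_t,u-C')$ equals $V_t$ near $\partial U$, so it extends to a competitor on $Y$. Thus $V_t\geq u-C'$ on $U$.

Taking $u=w_t$ gives $V_t\geq\ell_t-C$ on $U$, and therefore $|V_t|\leq C\log(1/t)$ on $Y$. On $\{t\xi_{S'}\geq1\}$ we have $V_t\le h_t\leq w_t$. So on that set
\begin{equation}\label{match}
V_t=h_t+O(1)=\ell_t+O(1).
\end{equation}

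\emph{Step 3: comparison with larger errors.} We claim that for each fixed $\Lambda$ and all small $t$,
\begin{equation}\label{comp}
v\in\cW^m_{\Lambda t}(Y),\quad v\leq h_t+\Lambda\quad\Longrightarrow\quad v\leq V_t+C_\Lambda .
\end{equation}
This follows from Step 1 outside $U$, and from (\ref{match}) where $t\xi_{S'}\geq1$. For the remaining points, apply Step 2 to $u=(1-\lambda)v+\lambda\psi\in\cW^m_0(U)$ with $\lambda=\Lambda t/\delta$. Where $t\xi_{S'}\leq1$ we have $\lambda\psi\geq-C_\Lambda$, so $u\geq v-C_\Lambda$. This proves (\ref{comp}). Since $h_t$ is tame, it follows that $|V_t-V_{t/2}|\leq C$.

\emph{Step 4: oscillation on small balls.} Choose $r_0=e^{-C/t}$ so that $h_t$ has bounded oscillation on balls of radius $r_0$. Apply Lemma \ref{kis} to $V_t$, with $C_*t$ in place of $t$. The resulting function is at most $h_t+C$, so it is at most $V_t+C$ by (\ref{comp}). Hence for every $x$ there is $r<r_0$ with
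$$\sup_{B(x,r)}V_t+C_*t\log(r_0/r)\leq V_t(x)+C .$$
The supremum is at least $V_t(x)$, so $r\geq e^{-C'/t}$. Therefore $V_t\leq V_t(x)+C$ on $B(x,e^{-C'/t})$ for every $x$, and $V_t$ is tame.
\end{proof}

\section{Proof of Theorem \ref{main1} and Theorem \ref{main3}}

Theorem \ref{barrier} is now established, so Proposition \ref{null} holds in every dimension.

\begin{proof}[Proof of Theorem \ref{main3}]
If (2) holds, integration gives $J(Z)>0$ for $\dim Z<n$. If $\beta^n\cdot Y=0$, then $\chi^n=0$ on $Y_\reg$. So $P_n=P_{n-1}$ there, and $J(Y)>0$.

If (1) holds, so does (\ref{hyp}). We show by Noetherian induction that every analytic $S\subset X$ has a neighborhood carrying an element of $\cS^{n-1}_{-\delta}$ for some $\delta>0$. Let $Z$ be a component of $S$, and let $E$ be the union of $E_Z$ and the other components. Take $e$ from Lemma \ref{cusp}. By induction we have such a function $e'$ near $\{\xi_E\geq L\}$ for some $L$. For large $A$, the function $\rmax(e,e'-A)$ equals $e$ where $\xi_E$ is close to $L$, and it equals $e'-A$ where $\xi_E$ is large. It therefore extends to a neighborhood of $S$.
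\end{proof}

For the rest of this section we are in the setting of Theorem \ref{main1}, with $\cM=X$. Let $Y\to X$ be a resolution which is an isomorphism over $X_\reg$, and let $\theta\geq\omega$ be a multiple of the K\"ahler form (\ref{blow}). The following observation is due to Liu \cite{L2}.

\begin{lemma}\label{adm}
Every solution $T$ satisfies $\tr_{T_\ac}\chi\leq c$ almost everywhere.
\end{lemma}

\begin{proof}
We have $\langle T^{n-1}\rangle\wedge\chi\geq T_\ac^{n-1}\wedge\chi$. For bounded potentials this follows from convolution and Fatou's lemma, and in general from plurifine locality. On the other hand, suppose that $\langle T^n\rangle\geq fB^n$ locally, where $B$ is a constant K\"ahler form. The mixed Monge-Amp\`ere inequality \cite[Proposition 1.11]{BEGZ} gives $T_\ac\wedge B^{n-1}\geq f^{1/n}B^n$ almost everywhere. Letting $B$ approach $T_\ac(x)$ through a countable dense set, we get $\langle T^n\rangle_\ac\leq T_\ac^n$. Hence $cT_\ac^n\geq nT_\ac^{n-1}\wedge\chi$, and $T_\ac>0$.
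\end{proof}

Now assume that the pair is $J$-nef. Then (\ref{hyp}) holds. By Proposition \ref{null}, $N$ is a proper analytic set, and there is a nonpositive $\psi\in\cS^{n-1}_{-\delta}(X\setminus N)$ of log type along $N$. Theorem \ref{barrier} and Lemma \ref{scales} give
\begin{equation}\label{quant}
w_t\in\cS^{n-1}_t(X),\qquad -C\log(1/t)\leq w_t\leq0 .
\end{equation}
Put $\chi_t=\chi+t^4\theta$ and $c_t=c+3t$. On $Y$ we consider
\begin{equation}\label{approx}
\tr_g\chi_t+f_t\frac{\theta^n}{g^n}=c_t,\qquad g=(1+3t)\omega+2t^2\theta+\ddc u_t>0,\qquad\sup u_t=0 .
\end{equation}
The constant $f_t$ is determined by integration, and $f_t\int\theta^n=3(1+c)t\alpha^n+O(t^2)$. So $f_t>0$ and $f_t\to0$. By (P2), the potential $w_t$ provides the subsolution required in Theorem \ref{chen}. Hence (\ref{approx}) has a smooth solution for small $t$. We write $G=f_t\theta^n/g^n$, and we let $\mu_1\geq\dots\geq\mu_n$ be the eigenvalues of $\chi_t$ with respect to $g$.

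The next proof uses an auxiliary Monge-Amp\`ere equation, in the spirit of \cite{GPT}; see also \cite{FM, FLZZ2}.

\begin{lemma}\label{c0}
Let $t\leq r\le1/2$, and let $w\in\cS^{n-1}_{-2r}(X\setminus N)$ be nonpositive and tend to $-\infty$ along $N$. Then $u_t\geq w-C\log(1/r)$, with $C$ independent of $t$, $r$ and $w$.
\end{lemma}

\begin{proof}
Let $\Lambda=C_1r^{-2n}$ with $C_1$ large. By uniform exponential integrability \cite{Ti}, $\Vol\{u_t<-s\}\leq Ce^{-s/C}$. Choose a smooth $\eta$ with values in $[0,1]$, equal to $1$ on $\{u_t\leq-s-1\}$ and to $0$ on $\{u_t\geq-s\}$. For a suitable $s=C\log(1/r)$ we have $\|\Lambda\eta\|_{L^2}\leq1$ and $\int\Lambda\eta\,\theta^n<\alpha^n$. By \cite{Ya} we can solve
$$(\omega+t^2\theta+\ddc\rho)^n=(\Lambda\eta+\lambda)\theta^n,\qquad\sup\rho=0,$$
with a bounded constant $\lambda>0$. The form $\omega$ is semi-positive and big on $Y$, and the densities are bounded in $L^2$. Under these conditions $\rho\geq-C$ uniformly in $t$, by \cite{EGZ, DPa}.

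At a minimum point of $u_t-w-r\rho$ on $Y\setminus N$,
$$g\geq\big((1-2r)\omega+t^2\theta+\ddc w\big)+r(\omega+t^2\theta+\ddc\rho).$$
So $\mu_1+\dots+\mu_{n-1}\leq c-2r+nt^2$, and (\ref{approx}) gives $\mu_n+G\geq2r$. Thus $g\leq\chi_t/r$ or $g^n\leq f_t\theta^n/r$. In both cases $r^n\Lambda\eta\,\theta^n\le g^n\leq Cr^{-n}\theta^n$, with $C$ independent of $C_1$. For $C_1>C$ this forces $\eta<1$, so $u_t>-s-1$ at that point. Hence $u_t-w-r\rho\geq-s-1$ everywhere.
\end{proof}

Apply the lemma to $w=(1-3r/\delta)w_r+(3r/\delta)\psi$, for small dyadic $r$. By (\ref{quant}),
\begin{equation}\label{c0bd}
u_t\geq-C\log(1/r)-Cr\xi_N\qquad(t\leq r).
\end{equation}
Let $X^\circ=X_\reg\setminus N$. Add to $\psi$ small multiples of $q$ from (\ref{blow}) and of $-\xi_{X_\sing}$, and decrease $\delta$. We obtain $\psi_1\in\cS^{n-1}_{-2\delta}(X^\circ;\theta)$ which tends to $-\infty$ along $Y\setminus X^\circ$. By Lemma \ref{c0}, $\psi_1\leq\psi\leq u_t+C$.

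The second order estimate follows the scheme of \cite{SW}. We take the trace with respect to $\theta$, so that only the ambient curvature of $\chi$ enters.

\begin{lemma}\label{c2}
We have $\tr_\theta g\leq Ce^{-C\psi_1}$ on $X^\circ$.
\end{lemma}

\begin{proof}
Let $F^{i\bar j}=g^{i\bar l}(\chi_t)_{k\bar l}\,g^{k\bar j}+Gg^{i\bar j}$, and write $F\cdot B=F^{i\bar j}B_{i\bar j}$. Locally $\tr_g\chi$ is the energy density of a holomorphic map from $(Y,g)$ to one of finitely many fixed K\"ahler manifolds of bounded curvature. The same is true of $\tr_g\theta$. Apply $\Delta_\theta$ to (\ref{approx}). Use the Bochner formula for these two maps and the inequality $\Delta_\theta G\geq G\Delta_\theta\log G$. Since $\tr_g\chi_t$ and $G$ are bounded, the curvature $R$ of $g$ satisfies
$$\theta^{p\bar q}F^{i\bar j}R_{i\bar jp\bar q}\leq C .$$
The Chern-Lu inequality for the identity map $(Y,\theta)\to(Y,g)$ reads
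$$\partial_i\partial_{\bar j}\log\tr_\theta g\geq-C\theta_{i\bar j}-\theta^{p\bar q}R_{i\bar jp\bar q}/\tr_\theta g .$$
Therefore
\begin{equation}\label{lu}
F\cdot\ddc\log\tr_\theta g\geq-CF\cdot\theta-C/\tr_\theta g .
\end{equation}

The form $B=\omega-\delta\theta+\ddc\psi_1\geq\delta\theta$ satisfies $P_{n-1}(B)\leq c-\delta$ with respect to $\chi_t$, for small $t$. In a frame where $\chi_t$ is the identity and $g$ is diagonal,
$$F\cdot B\geq\sum_{i<n}\mu_i^2B_{i\bar i}\geq\sum_{i<n}\Big(2\mu_i-\frac1{B_{i\bar i}}\Big)\geq2(c_t-G-\mu_n)-c+\delta .$$
We also have $F\cdot g=c_t+(n-1)G$ and $\ddc(\psi_1-u_t)\geq B+\delta\theta-g$. Moreover $F\cdot\theta\geq G(G/f_t)^{1/n}$, which gives $(n+1)G\leq\frac\delta2F\cdot\theta+Cf_t$. For small $t$ it follows that
\begin{equation}\label{bar}
F\cdot\ddc(\psi_1-u_t)\geq\frac\delta2-2\mu_n+\frac\delta2F\cdot\theta .
\end{equation}

Consider a maximum point of $\log\tr_\theta g+A(\psi_1-u_t)$, with $A$ large. By (\ref{lu}) and (\ref{bar}), either $\tr_\theta g\leq C$ there, or $\mu_n\geq\delta/8$, which also gives $\tr_\theta g\le C$. Since $\psi_1-u_t\leq C$ and $u_t\leq0$, the lemma follows.
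\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
\emph{Existence.} Assume (1). We have $g\geq\chi/c_t$. By Lemma \ref{c2}, equation (\ref{approx}) is uniformly elliptic on compact subsets of $X^\circ$, and its left side is convex in $g$. The complex Evans-Krylov estimate \cite{TWWY} and the Schauder estimates give local $C^\infty$ bounds. So a subsequence of $u_t$ converges in $C^\infty_{\mathrm{loc}}(X^\circ)$ to a function $\varphi\leq0$, and $T=\omega+\ddc\varphi$ satisfies $\tr_T\chi=c$ on $X^\circ$.

Since $X$ is normal, $\varphi$ extends to $X$ with $T\geq\chi/c$. Non-pluripolar products put no mass on proper analytic sets, so $T$ is a solution. Passing to the limit in (\ref{c0bd}) and choosing $r$ comparable to $1/\xi_N$, we get $\varphi\geq-C\log\xi_N-C$. This is (\ref{loglog}), and it implies (2).

\emph{Uniqueness.} Let $\omega+\ddc v$ be any solution. The form $\Phi=cT^{n-1}-(n-1)T^{n-2}\wedge\chi$ is smooth, closed and strictly positive on $X^\circ$. The derivative of $A\mapsto\tr_A\chi$ at $T$ in the direction $B$ is $-n\Phi\wedge B/T^n$. By convexity and Lemma \ref{adm},
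$$\Phi\wedge\ddc(v-\varphi)\geq0\qquad\text{on }X^\circ .$$
The same holds for $h=\max(v-\varphi-a,0)$ in place of $v-\varphi$, for any $a\in\mathbb R$. The function $h$ lies in $W^{1,2}_{\mathrm{loc}}(X^\circ)$. With $\xi=\xi_{N\cup X_\sing}$, it satisfies $h\leq C\log\xi+C$.

Fatou's lemma gives $\int_{X^\circ}\omega\wedge\Phi\leq c\alpha^n$. Let $\kappa$ be a smooth convex function which vanishes on $[3,\infty)$ and has $\kappa''\geq1$ on $[1,2]$. From $\int\ddc\kappa(\xi/L)\wedge\Phi=0$ and $\ddc\xi\leq C\omega$ we obtain
$$\int_{\{L\leq\xi\leq2L\}}d\xi\wedge d^c\xi\wedge\Phi\leq CL .$$
Let $\zeta$ be a cut-off function of $\xi/L$, equal to $1$ for $\xi\leq L$ and to $0$ for $\xi\geq2L$. Caccioppoli's inequality gives
$$\int\zeta^2dh\wedge d^ch\wedge\Phi\leq4\int h^2d\zeta\wedge d^c\zeta\wedge\Phi\leq\frac{C(\log L)^2}L .$$
Letting $L\to\infty$, we see that $h$ is constant on the connected set $X^\circ$. Since $a$ is arbitrary, $v-\varphi$ is constant.

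\emph{Necessity.} Assume (2). Vanishing of Lelong numbers on a manifold is equivalent to local integrability of all $e^{-l\varphi}$, so it does not depend on the resolution. By Lemmas \ref{adm} and \ref{berg}, for every $\varepsilon>0$ there is a smooth form $A\geq0$ in $\alpha+\varepsilon[\theta]$ on $Y$ with $P_n(A)\leq c+\varepsilon$. Given an irreducible $Z\subset X$ of dimension $p$, choose an irreducible $Z'\subset Y$ mapping onto $Z$, and write $\dim Z'=p+l$. By (P1),
$$\int_{Z'}\big((c+\varepsilon)A^p-pA^{p-1}\wedge\chi\big)\wedge\theta^l\geq0 .$$
As $\varepsilon\to0$, the integral tends to $J(Z)$ times the volume of a general fiber of $Z'\to Z$. Hence $J(Z)\geq0$.
\end{proof}

\section{Examples}

In this section we prove Theorem \ref{main2}. The obstruction to boundedness is a flat line bundle on a nodal curve which is not unitary. Such bundles are known to obstruct semi-positivity; see Koike \cite{Ko}. We need a quantitative form of this obstruction.

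\begin{lemma}\label{node}
Let $\Gamma$ be a rational curve in a compact K\"ahler manifold whose only singularity is one node. Let $\nu:\mathbb P^1\to\Gamma$ be the normalization, with $\nu(0)=\nu(\infty)$. Let $\eta$ be a smooth closed real $(1,1)$-form such that $\nu^*\eta+\ddc f=0$ for a smooth $f$ with $f(0)\neq f(\infty)$. Then every $\eta$-psh function $\varphi$ satisfies
$$\varphi\leq C-C^{-1}\log\big(2+|\log\dist(\cdot,\Gamma)|\big).$$
\end{lemma}

\begin{proof}
For $z\in\mathbb P^1$ and large $L$ put
$$\Psi(z,L)=\sup_{B(\nu(z),e^{-L})}\varphi-f(z),\qquad M(L)=\sup_z\Psi(z,L).$$
Choose $l$ small coordinate discs $\Delta_a$ whose concentric half discs $\Delta'_a$ cover $\mathbb P^1$. Near $\nu(\overline{\Delta_a})$ choose coordinates with $\nu(z)=(z,0)$, and a potential $p_a$ of $\eta$ with $p_a(z,0)=-f(z)$. Let $U_a(z,L)$ be the supremum of $\varphi+p_a$ on the Euclidean ball of radius $e^{-L}$ around $(z,0)$. It is subharmonic in $z$, and for some $C_0$,
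\begin{equation}\label{charts}
\Psi(z,L+C_0)-Ce^{-L}\leq U_a(z,L)\leq\Psi(z,L-C_0)+Ce^{-L}.
\end{equation}
By the three circles theorem, a subharmonic function $V\leq0$ on $\Delta_a$ satisfies
\begin{equation}\label{circ}
\sup_{|z-z_0|\leq\rho}V\geq C\log(1/\rho)\,\sup_{\Delta'_a}V\qquad(z_0\in\Delta_a',\ \rho\text{ small}).
\end{equation}

Put $R=(2l+2)C_0+1$ and
$$\varepsilon=M(L-R)-M(L+R)+e^{-L},\qquad M_*=M(L-R)+Ce^{-L}.$$
Then $U_a(\cdot,L')\leq M_*$ for $L'\geq L$. For some $a$, the supremum of $U_a(\cdot,L+R-C_0)$ on $\Delta_a'$ is at least $M_*-C\varepsilon$. By (\ref{circ}) with a fixed $\rho$ and by (\ref{charts}), such a bound passes to any overlapping half disc, at the cost of decreasing the second argument by $2C_0$. After at most $l-1$ steps, we get for every $a$
$$\sup_{\Delta'_a}U_a(\cdot,L+C_0+1)\geq M_*-C\varepsilon .$$

Now use (\ref{circ}) with $\rho=e^{-L-C_0-1}$. For every $z_0\in\mathbb P^1$ we find
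$$M_*-CL\varepsilon\leq\Psi(z_0,L)\leq M_* .$$
But $\Psi(0,L)-\Psi(\infty,L)=f(\infty)-f(0)\neq0$. Hence $M(L-R)-M(L+R)\geq1/(CL)$ for large $L$. Summing gives $M(L)\leq C-C^{-1}\log L$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Take a nodal plane cubic in $\mathbb P^n$, parametrized so that $0$ and $\infty$ map to the node. Four general hyperplanes cut it transversally in $12$ smooth points. We can arrange that the parameters $z_1,z_2$ of two of them satisfy $|z_1|\neq|z_2|$. Let $X$ be the blow-up of the $12$ points, $E_i$ the exceptional divisors, $L$ the hyperplane class and $\Gamma$ the strict transform of the cubic.

The class $H=4L-\sum E_i$ is base point free, with $H\cdot\Gamma=0$ and $H^n=4^n-12>0$. The class $H+L$ is base point free and positive on all curves, so it is ample. The ideal sheaf of the cubic is generated by cubics, so the base locus of $H-L$ lies in $\Gamma$.

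Choose an ample class $\beta_0$ such that $\alpha_0=\beta_0+E_1-E_2$ is ample. For large $K$ put
$$\alpha=\alpha_0+KH,\qquad\beta=\beta_0+bH,$$
where $b$ is determined by $\alpha^n=n\alpha^{n-1}\cdot\beta$. Then $c=1$ and $b=K/n+O(1)$, so both classes are K\"ahler. For $1\leq p<n$, the number $\kappa=(K-pb)/2$ tends to infinity with $K$, and
$$\alpha-p\beta=\big(\alpha_0-p\beta_0+\kappa(H+L)\big)+\kappa(H-L).$$
The first summand is K\"ahler for large $K$. Hence $J(Z)=\alpha^{p-1}\cdot(\alpha-p\beta)\cdot Z>0$ for every irreducible $Z\neq\Gamma$ of dimension $p$. Also $J(\Gamma)=0$. So the pair is $J$-nef and $N=\Gamma$.

Let $\eta=\omega-\chi$, and solve $\nu^*\eta+\ddc f=0$ on $\mathbb P^1$. The number $f(\infty)-f(0)$ depends only on the class $\alpha-\beta=E_1-E_2+(K-b)H$. The class $H$ has a representative vanishing on $\Gamma$, since its morphism contracts $\Gamma$. For the curvature form of a hermitian metric on $\mathcal O(E_1-E_2)$, with canonical meromorphic section $s$, we can take
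$$f=\log|s|^2\circ\nu-\log\Big|\frac{z-z_1}{z-z_2}\Big|^2 .$$
Thus $f(\infty)-f(0)=\log|z_1/z_2|^2\neq0$. The solution satisfies $T\geq\chi$, so $\varphi$ is $\eta$-psh, and Lemma \ref{node} completes the proof.
\end{proof}

\end{document}
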